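# Wilson-type bases for positive line bundles and Shiffman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ be a positive line bundle on a compact complex manifold $M$. We construct an orthonormal basis of $H^0(M,L^k)$ which, in every $L^p$ norm with $0<p\le\infty$, is equivalent after normalization to the unit vector basis of $\ell^p$, uniformly in $k$. This proves Shiffman's conjecture that these spaces have uniformly bounded orthonormal bases. It also shows that, in every fixed dimension, the spaces of homogeneous polynomials on the complex ball with the supremum norm are uniformly isomorphic to finite-dimensional $\ell^\infty$ spaces. Bourgain had proved this for the ball of $\mathbb C^2$.

## 1. Introduction

Let $M$ be a compact connected complex manifold of dimension $n\ge1$. Let $L$ be a holomorphic line bundle with a smooth Hermitian metric of positive curvature $\Theta$. We give $M$ the Kähler form $\omega=\frac i2\Theta$ and the volume form $dV=\omega^n/n!$. Let $F$ be any Hermitian holomorphic vector bundle, and put
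$$H_k=H^0(M,L^k\otimes F),\qquad d_k=\dim H_k .$$
For $M=\mathbb{CP}^n$, $L=\mathcal O(1)$ and $F$ the trivial line bundle, $H_k$ is the space of homogeneous polynomials of degree $k$ on $\mathbb C^{n+1}$. Its $L^p$ norms are then, up to normalization, those of the unit sphere.

### Previous results

*Bounded bases.* Rudin asked whether the spaces of homogeneous polynomials have orthonormal bases bounded independently of the degree. Bourgain proved this in $\mathbb C^2$ [3] and $\mathbb C^3$ [5]. It was recently proved in all dimensions by Gonçalves, Ferreira and Radziwiłł [10] and by Wang, Zhang and Zhu [20]. Both proofs use monomials and quadratic exponential sums.

Shiffman [19] conjectured that uniformly bounded orthonormal bases exist for every $(M,L)$. He constructed bounded orthonormal systems of size $\beta d_k$ for some $\beta>0$. The best general result I know is due to Marzo and Ortega-Cerdà [17]. It gives $(1-\varepsilon)d_k$ sections, with a bound depending on $\varepsilon$.

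For the related problem on spherical harmonics, He, Wang, Zhang and Zhu [11] and Dai and Ran [6] transplant Wilson or local cosine systems to small charts. Their localized systems span all but a vanishing fraction of the space, and the remainder is treated by supremum norm estimates.

*Isomorphic type.* Ryll and Wojtaszczyk [18] showed that the spaces of homogeneous polynomials, with the supremum norm, have projection constants bounded independently of the degree. They are therefore a natural test case for the finite-dimensional $P_\lambda$ problem, which asks whether a bounded projection constant forces a bounded Banach–Mazur distance to $\ell^\infty_d$ [12, Problem 23]. Bourgain [4] proved that this distance is bounded for the ball of $\mathbb C^2$. I know of no such result in higher dimension. Bounded orthonormal bases do not supply these isomorphisms, since the sum of the elements of such a basis has supremum norm at least $c\sqrt{d_k}$.

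### New results

**Theorem A.** Each $H_k$, $k\ge1$, has an orthonormal basis $e_{k,1},\dots,e_{k,d_k}$ such that, for every $0<q\le1$,
$$\sup_{x\in M}\sum_i|e_{k,i}(x)|^q\le C_qk^{nq/2},\qquad \max_i\int_M|e_{k,i}|^q\,dV\le C_qk^{nq/2-n},\tag{1}$$
and, for every $0<p\le\infty$ and $a\in\mathbb C^{d_k}$,
$$C_p^{-1}\|a\|_{\ell^p}\le k^{\frac np-\frac n2}\Big\|\sum_ia_ie_{k,i}\Big\|_{L^p}\le C_p\|a\|_{\ell^p}.\tag{2}$$
The constants do not depend on $k$. For $1\le p\le\infty$ they do not depend on $p$ either.

**Corollary B (Shiffman's conjecture).** The spaces $H_k$ have orthonormal bases $(s_{k,l})_l$ with $\sup_{k,l}\|s_{k,l}\|_{L^\infty}<\infty$.

**Corollary C.** For every $n$ there is a constant $C_n$ with the following property. For all $k$ and all $1\le p\le\infty$, the space of homogeneous polynomials of degree $k$ on $\mathbb C^{n+1}$, with the $L^p$ norm of the sphere, is at Banach–Mazur distance at most $C_n$ from $\ell^p_d$, where $d=\binom{n+k}{n}$.

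### The method

Our basis has a parallel in the work of Bargetz, Debrouwere and Nigsch [2], who use a single Wilson basis [8] to represent a whole scale of function spaces as sequence spaces. They factor its coefficient map as $v\circ C_\psi$. Here $C_\psi$ is the coefficient map of a localized, redundant frame, and the matrix $v$ removes the redundancy. This matrix couples distant points of phase space, which evades the Balian–Low theorem. It is nevertheless so sparse that it acts on all the sequence spaces at once.

The coefficient map of our basis on $M$ has a factorization of similar form. Here too there is a Balian–Low phenomenon: there are no uniform Riesz bases of reproducing kernels [13]. A localized frame is easy to find (§2). The difficulty is the matrix $v$, because $M$ has no analogue of the reflection $\xi\mapsto-\xi$. We build it in three steps.

1. A higher-dimensional form of the $2\times2$ unitary matrix behind Wilson bases shows that $n$-th finite differences of $k\mapsto H_k$ are trivial, in a suitable sense (§3).
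2. Summing these relations over dyadic scales gives a sparse trivialization of $H_k\oplus\mathbb C^N$ with $N=O(k^n)$ (§4). This is a finite form of Pełczyński's decomposition method, which also appears in [4].
3. A cancellation argument removes $\mathbb C^N$ (§§5–6).

The description of localized bases by equivalences of projections is familiar from the theory of Wannier functions; see [14].

## 2. Local and sparse operators

All objects below come in families, indexed by $k$ and possibly other parameters. The words *bounded*, *configuration*, *local* and *sparse* always include uniformity of the constants over the family.

### 2.1. The Bergman kernel

Put $\delta_k=\sqrt k\operatorname{dist}$ and $\mu_k=k^n\,dV$. A $\delta_k$-ball of radius $r$ has $\mu_k$-measure at most $Cr^{2n}$, and at least $cr^{2n}$ if $r\le1$.

Let $\Pi_k$ be the orthogonal projection onto $H_k$, and let $\Pi_k(x,y)$ be its kernel with respect to $\mu_k$. All bundles carry their Chern connections. For nearby points, $\tau(x,y)$ is parallel transport along the shortest geodesic from $y$ to $x$.

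We use two standard results.

**(B1)** There are $C>0$ and $0<\gamma\le1$ such that, for all $k\ge1$,
$$|\Pi_k(x,y)|+k^{-1/2}|\nabla_x\Pi_k(x,y)|\le Ce^{-2\gamma\delta_k(x,y)}.$$

**(B2)** For each fixed $R$, uniformly on $\delta_k(x,y)\le R$ as $k\to\infty$,
$$\Pi_k(x,y)=\pi^{-n}e^{-\delta_k(x,y)^2/2}\,\tau(x,y)+o(1).$$

For (B1) see [16, Theorem 1]; finitely many small $k$ are covered by enlarging $C$. Statement (B2) is the leading term of the near-diagonal expansion [7], [15, Theorem 4.2.1].

### 2.2. Two equivalence relations

A *configuration at scale $k$* is a finite set $X$ with a map to $M$, not necessarily injective, such that boundedly many elements lie over any $\delta_k$-ball of radius $1$. Distances between elements are measured in $M$. The volume bounds give
$$|X|\le Ck^n,\qquad \sup_{y\in M}\sum_{x\in X}e^{-t\delta_k(x,y)}\le C_t\quad(t>0).\tag{3}$$
We write $1_X$ for the identity of $\ell^2(X)$ and $I_N$ for the identity of $\mathbb C^N$. All projections are orthogonal.

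Consider kernel operators between finite direct sums of spaces $\ell^2(X)$ and $L^2(\mu_k;V)$, where $V$ is a Hermitian bundle. Set
$$\|T\|_{(t)}=\max\Big\{\sup_x\int|T(x,y)|e^{t\delta_k(x,y)}dy,\ \ \sup_y\int|T(x,y)|e^{t\delta_k(x,y)}dx\Big\},$$
where integration is against counting measure or $\mu_k$. This norm is complete, submultiplicative and invariant under adjoints. By Schur's test it dominates the operator norm. Composing $T$ with a bundle map $b$ increases it by a factor of at most $\sup|b|$. Unless stated otherwise, $\|T\|$ means $\|T\|_{(\gamma)}$.

We call $T$ *local* if $\|T\|_{(t)}$ is bounded for some fixed $t>0$. For projections, we write $P\sim Q$ if $U^*U=P$ and $UU^*=Q$ for some local $U$. This relation is preserved under boundedly many compositions and direct sums. It is also preserved when $k$ is replaced by a comparable scale, the $L^2$ spaces being identified by a scalar unitary.

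A matrix $T$ indexed by arbitrary finite sets is *sparse* if, for every $0<q\le1$,
$$\sup_x\sum_y|T(x,y)|^q+\sup_y\sum_x|T(x,y)|^q\le C_q.$$
We write $P\simeq Q$ if $U^*U=P$ and $UU^*=Q$ for some sparse $U$. We use the following facts.

- Permutation matrices, and unitary matrices of bounded size, are sparse.
- Adjoints of sparse matrices, and products of boundedly many sparse matrices, are sparse.
- A direct sum of *arbitrarily many* uniformly sparse matrices is sparse.
- Local matrices on configurations are sparse, by (3).

### 2.3. Perturbation

Suppose that our operators depend on a parameter tending to a limit, and that their norms stay bounded. We write $S\approx T$ if $\|S-T\|\to0$, uniformly in all other parameters. The following standard lemma holds for any fixed exponent in the norm.

**Lemma 1.** Sufficiently near the limit, the following hold.

(a) If $Z=Z^*$ and $Z^2\approx Z$, there is a projection $Z'\approx Z$ which is a limit of polynomials in $Z$ without constant term.

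(b) If $P,Q$ are projections, $T=QTP$ and $T^*T\approx P$, there is $U=QUP\approx T$ with $U^*U=P$. In particular, $Q\sim P\oplus(Q-UU^*)$.

(c) Let $Q,P_1,\dots,P_m$ be projections, with $m$ fixed. If $P_iP_l\approx0$ for $i\ne l$ and $Q\approx\sum P_i$, then $Q\sim P_1\oplus\dots\oplus P_m$.

*Proof.* Put $\psi(u)=(1+u)^{-1/2}-1$. Its power series gives $\|\psi(S)\|\le2\|S\|$ when $\|S\|\le\frac12$.

For (a), take $Z'=Z+(Z-\frac12)\psi(4Z^2-4Z)$. Then $2Z'-1$ is the sign of $2Z-1$.

For (b), take $U=T+T\psi(T^*T-P)$. The row operator $(U,\ Q-UU^*)$ implements the stated equivalence.

For (c), apply (b) to the row operator $T=(QP_1,\dots,QP_m)$. Then $Q-UU^*\approx Q-\sum QP_iQ\approx0$, and a projection of norm less than $1$ is zero. ∎

### 2.4. A localized frame

Let $\varepsilon>0$ be small. A maximal $\varepsilon$-separated set for $\delta_k$ gives a partition of $M$ into Borel *cells* $B$. Each cell contains the ball of radius $\varepsilon/2$ about its centre $x_B$ and lies in the ball of radius $\varepsilon$. Consider the orthonormal *cell sections*
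$$\mu_k(B)^{-1/2}\,1_B(x)\,\tau(x,x_B)v,$$
where $v$ runs through an orthonormal basis of the fibre at $x_B$.

Let $D$ be the projection onto their span. It commutes with the indicator functions of cells, and
$$\|D\|\le e^2,\qquad \|\Pi_k-D\Pi_k\|\le C\varepsilon.\tag{4}$$
The first bound holds because $|D(x,y)|=\mu_k(B)^{-1}$ on $B\times B$, and the kernel vanishes off these sets. For the second, (B1) gives, for $x\in B$,
$$\Pi_k(x,y)=\tau(x,x_B)\Pi_k(x_B,y)+O\big(\varepsilon e^{-2\gamma\delta_k(x_B,y)}\big).$$
The operator $D$ fixes the first term and preserves the bound on the error.

**Lemma 2.** (a) For every $k\ge1$ there are a configuration $X_k$ and a local projection $P_k$ on $\ell^2(X_k)$ with $P_k\sim\Pi_k$.

(b) There is $\beta>0$ such that, for all large $k$, we have $P_k\sim R_k\oplus1_{Y_k}$. Here $R_k$ is a local projection on $\ell^2(X_k)$ and $Y_k$ is a configuration with $|Y_k|\ge\beta k^n$.

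*Proof.* (a) Apply Lemma 1(b) to $T=D\Pi_k$ as $\varepsilon\to0$, and then fix $\varepsilon$. This gives a local isometry of $H_k$ into the range of $D$. The cell sections identify that range, by a local unitary, with $\ell^2(X_k)$ for a configuration $X_k$.

(b) This is Shiffman's construction [19]. Let $Y_k$ be a maximal $r$-separated set for $\delta_k$, with $r\ge1$. Then $|Y_k|\ge cr^{-2n}k^n$. Choose a unit vector $v_y$ in the fibre over each $y\in Y_k$, and let $T:\ell^2(Y_k)\to H_k$ have the unit columns
$$\Pi_k(\cdot,y)v_y\big/\langle\Pi_k(y,y)v_y,v_y\rangle^{1/2}.$$
By (B2), the denominators are bounded below for large $k$. By (B1) and (3), $\|T\|\le C$ and $\|T^*T-1_{Y_k}\|\le Ce^{-\gamma r/2}$, with $C$ independent of $r$. Apply Lemma 1(b) as $r\to\infty$ and fix $r$. Finally, use (a) to transfer the complementary projection to $\ell^2(X_k)$. ∎

Our goal is to prove that $P_k\simeq I_{d_k}$.

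## 3. A finite difference relation

In the Zak transform picture of [8], a Wilson basis comes from two quasi-periodic functions $s_1,s_2$. Each must vanish somewhere, but $|s_1|^2+|s_2|^2=1$ after normalization. Hence the matrix
$$\begin{pmatrix}s_1&-\bar s_2\\ s_2&\bar s_1\end{pmatrix}$$
is unitary. This matrix is Clifford multiplication by $(s_1,s_2)$, from even to odd forms. We use Clifford multiplication by $n$ smooth sections of $L^j$. These cannot avoid common zeros, but their common zeros can be confined to small separated sets.

**Lemma 3.** There are $c,C>0$ such that, for every $j\ge1$, there exist a smooth section $s$ of $\mathbb C^n\otimes L^j$, a smooth function $\rho:M\to[0,1]$ and finitely many sets $S_\nu\subset M$ with the following properties:

- $|s|^2+\rho^2=1$ and $|\nabla s|+|\nabla\rho|\le C\sqrt j$;
- $\rho=0$ outside $\bigcup S_\nu$;
- in the metric $\delta_j$, the sets $S_\nu$ have diameter at most $2$ and mutual distances at least $c$.

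*Proof.* We use an elementary version of Donaldson's colouring argument [9]. In this proof, lengths and gradients refer to $\delta_j$.

Fix $0<r\le1$ with $4r$ less than the injectivity radius of $(M,\omega)$. Cover $M$ by the open balls $B_\nu$ of radius $r$ about the points of a maximal $r$-separated set. Colour them with a fixed number $m$ of colours, so that the doubled balls $2B_\nu$ of any one colour are disjoint.

Radial parallel transport gives a unit frame $u_\nu$ of $L^j$ on $2B_\nu$. The curvature of $L^j$ is bounded in the rescaled metric, so $|\nabla u_\nu|\le C$. Take cutoffs $0\le\phi_\nu\le1$ supported in $2B_\nu$, equal to $1$ on $\overline{B_\nu}$, with bounded gradients. Every section
$$f=\sum_\nu a_\nu\phi_\nu u_\nu,\qquad a_\nu\in\mathbb C^n,\quad|a_\nu|\le1,$$
satisfies $|f|+|\nabla f|\le C$. In normal coordinates, $f/u_\nu$ restricted to $\partial B_\nu$ is thus a uniformly Lipschitz map from a fixed $(2n-1)$-sphere to $\mathbb C^n$. So for $\eta\le1$, the $\eta$-neighbourhood of its image has volume at most $C_1\eta$.

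Put $\eta_0=1$. Choose $0<\eta_i\le\eta_{i-1}/4$ so that $C_1\eta_i$ is less than the volume of a ball of radius $\eta_{i-1}/4$ in $\mathbb C^n$.

Start with all $a_\nu=0$ and treat the colours in order. For each $\nu$ of colour $i$, the volume bound lets us choose $|a_\nu|\le\eta_{i-1}/4$ so that the updated sum has norm at least $\eta_i$ on $\partial B_\nu$. Later colours change the sum by at most $\sum_{l>i}\eta_{l-1}/4\le\eta_i/3$.

The final section therefore satisfies $|f|\ge\eta_m/2$ on $\Sigma=\bigcup\partial B_\nu$. Hence $|f|\ge\eta_m/4$ within a fixed distance $c$ of $\Sigma$. Put
$$S_\nu=\Big\{x\in B_\nu\setminus\bigcup_{l<\nu}B_l:\ \delta_j(x,\Sigma)>c\Big\},$$
discarding empty sets. Any path joining two of these sets meets $\Sigma$, so they are $c$-separated.

Finally, fix a smooth $\vartheta:[0,\infty)\to[0,\pi/2]$ which vanishes near $0$ and equals $\pi/2$ on $[\eta_m/4,\infty)$. Set $s=\sin(\vartheta(|f|))\,f/|f|$ and $\rho=\cos(\vartheta(|f|))$. ∎

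For a polynomial $f=\sum_{k\ge1}c_kz^k$ with nonnegative integer coefficients, put
$$P[f]=\bigoplus_kP_k^{\oplus c_k},\qquad P^\perp[f]=\bigoplus_k(1_{X_k}-P_k)^{\oplus c_k}.$$
For a polynomial with integer coefficients, let $f=f^+-f^-$ be its decomposition according to the signs of the coefficients. Define
$$\Delta_{k,j}=z^k(1-z^j)^n.$$

**Proposition 4.** There is an integer $A\ge2n$ such that, for all $j\ge1$ and $Aj\le k\le3Aj$, there are configurations $X,Y$ at scale $k$ with
$$P[\Delta_{k,j}^+]\oplus1_X\sim P[\Delta_{k,j}^-]\oplus1_Y.$$

*Proof.* The argument is a quantized form of the difference bundle construction [1]. The symbol $\approx$ refers to $A\to\infty$, uniformly in the allowed pairs $(j,k)$. Until the last step, all constants are independent of $A$.

*Step 1: almost commutation.* Consider the bundle
$$V=\Lambda^\bullet(\mathbb C^n\otimes L^j)\otimes L^k\otimes F=V^+\oplus V^-,$$
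split into even and odd degrees. Its part of degree $i$ consists of $\binom ni$ copies of $L^{k+ij}\otimes F$. So its Bergman projection $\Pi=\Pi^++\Pi^-$ satisfies $\Pi^\pm\sim P[\Delta_{k,j}^\pm]$.

We have $k\ge A$ and $1\le(k+ij)/k\le1+n/A$. Hence $\Pi$ satisfies (B1) at scale $k$, and it satisfies (B2) as $A\to\infty$, with $\tau$ the parallel transport of $V$.

Call an endomorphism $b$ of $V$ *slow* if $|b|\le C$ and $|\nabla b|\le C\sqrt j$. For such $b$ and nearby $x,y$,
$$|b(x)\tau(x,y)-\tau(x,y)b(y)|\le CA^{-1/2}\delta_k(x,y).$$
By (B2), the kernel of $b\Pi-\Pi b$ tends to zero uniformly on $\delta_k\le R$, for each $R$. By (B1), it is dominated by $Ce^{-2\gamma\delta_k}$. Therefore $b\Pi\approx\Pi b$.

Let $D=D^++D^-$ be the cell projection of $V$ at scale $k$, with $\varepsilon=1/A$. By (4), $D\Pi\approx\Pi\approx\Pi D$. Thus every slow $b$ satisfies
$$b\Pi\approx\Pi b,\qquad Db\Pi\approx b\Pi.\tag{5}$$

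*Step 2: an isometry.* Take $s,\rho,S_\nu$ from Lemma 3, and put $\sigma=(s\wedge\cdot)+(s\wedge\cdot)^*$. This endomorphism is slow and self-adjoint. It interchanges $V^+$ and $V^-$, and $\sigma^2=|s|^2$.

Let $\Omega_\nu$ be the union of the cells meeting $S_\nu$. For large $A$, these sets have $\delta_k$-diameter at most $C\sqrt A$ and mutual distances at least $c\sqrt A/2$. Let $\chi_\nu$ be their indicator functions and let $\chi=\sum\chi_\nu$. Then $\chi\rho=\rho$, and each $\chi_\nu$ commutes with $D$.

Define the projections $G=\chi D^+$ and $Q=\Pi^-+G$. By (5),
$$T:=Q(\sigma+\rho)\Pi^+=\Pi^-\sigma\Pi^++D^+\rho\,\Pi^+\approx(\sigma+\rho)\Pi^+.$$
Since $(\sigma+\rho)^2=1+2\rho\sigma$ and $\sigma$ is odd, $T^*T\approx\Pi^+$. Lemma 1(b) gives $U\approx T$ such that
$$\Pi^-\oplus G\sim\Pi^+\oplus Z,\qquad Z=Q-UU^*.\tag{6}$$

*Step 3: the defect splits into blocks.* Let $\kappa=\pm1$ on $V^\pm$. Expanding $(\sigma+\rho)\Pi^+(\sigma+\rho)$ and using (5), we get
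$$UU^*\approx(1-\rho^2)\Pi^-+\rho^2\Pi^++\rho\sigma\Pi.$$
Hence
$$Z\approx G-h\Pi,\qquad h=\rho^2\kappa+\rho\sigma.$$
The endomorphism $h$ is slow, and $\chi h=h\chi=h$. By (5),
$$\chi Dh\Pi=Dh\Pi\approx h\Pi,\qquad h\Pi D\chi\approx\Pi h\chi\approx h\Pi.$$
So $h\Pi\approx\chi Dh\Pi D\chi$.

The kernel of $Dh\Pi D$ is $O(e^{-2\gamma\delta_k})$, and the distances between the $\Omega_\nu$ tend to infinity. Therefore the sum of its blocks joining different $\Omega_\nu$ tends to zero in norm. The map $S\mapsto\sum_\nu\chi_\nu DSD\chi_\nu$ is bounded for our norm and fixes $G$. We conclude that
$$Z\approx Z_0:=\sum_\nu\chi_\nu DZD\chi_\nu.$$

The operator $Z_0$ is self-adjoint, and $Z_0^2\approx Z_0$. Lemma 1(a) gives a projection $Z'\approx Z$ of the form $Z'=\sum Z'_\nu$, where the $Z'_\nu\le\chi_\nu D$ are projections. By Lemma 1(c), $Z\sim Z'$.

*Step 4: trivializing the blocks.* Now fix $A$ large enough for the preceding steps. The range of each $\chi_\nu D$ has bounded dimension. Its unit vectors are uniformly bounded sections, supported in the set $\Omega_\nu$ of bounded diameter.

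Choose an orthonormal basis of the range of each $Z'_\nu$, and place its labels at a point of $\Omega_\nu$. This gives a configuration $X$ with $Z'\sim1_X$. In the same way, $G\sim1_Y$ for a configuration $Y$. Substituting in (6) proves the proposition. ∎

From now on $A$ is fixed.

## 4. Summation over dyadic scales

The next proposition replaces $P_K$ by a projection of much smaller rank, which becomes trivial after adding a small identity matrix.

**Proposition 5.** There is a constant $C_0$ such that, for all integers $K$ and $m\ge0$ with $A2^m\le K$, there is a matrix projection $Q=Q_{K,m}$ with the following properties.

(a) We have $\operatorname{rk}Q\le C_0K^{n-1}2^m$. Moreover, $Q\oplus I_{N-\operatorname{rk}Q}\simeq I_N$ for every integer $N\ge C_0K^{n-1}2^m$.

(b) Fix $\theta>0$. If $2^m\ge\theta K$, then $Q$ acts on a configuration at scale $K$, and $P_K\oplus1_X\sim Q\oplus1_Y$ for configurations $X,Y$ at scale $K$. The constants here may depend on $\theta$.

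*Proof.* For $f=\sum c_kz^k$, put $w(f)=\sum|c_k|k^n$. The row operator $(P_k,\ 1_{X_k}-P_k)$ is local. Hence, if the coefficients of $f$ are nonnegative integers,
$$P[f]\oplus P^\perp[f]\simeq I_N\quad\text{with }N\le Cw(f).\tag{7}$$

*Step 1: a polynomial identity.* Let $l_*$ be the largest integer with $A2^{l_*}\le K$. For $0\le l\le l_*$, put
$$N_l=\lfloor K/2^l\rfloor-A\ge0,\qquad K_l=K-2^lN_l\in[A2^l,(A+1)2^l),$$
$$f_l=z^{K_l}\sum_{i=0}^{n-1}\binom{N_l}{i}(z^{2^l}-1)^i.$$
Also put $f_{l_*+1}=z^K$. Since $z^K=z^{K_l}(1+(z^{2^l}-1))^{N_l}$, each $f_l-z^K$ vanishes to order at least $n$ at $z=1$.

Fix $l\le l_*$. All exponents in $f_l$ and $f_{l+1}$ are congruent to $K$ modulo $2^l$. They lie in $[A2^l,3A2^l]$, because $2(A+n)\le3A$. The absolute values of the coefficients of these two polynomials sum to at most $C(K/2^l)^{n-1}$. In particular,
$$w(f_l)\le CK^{n-1}2^l.\tag{8}$$

It follows that $f_{l+1}-f_l=z^{K_l}g(z^{2^l})$, where $g\in\mathbb Z[u]$ has degree at most $2A$ and vanishes to order at least $n$ at $u=1$. Divide $g$ by $(1-u)^n$. As its degree is bounded, we obtain integers $c_{l,k}$ with
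$$f_{l+1}-f_l=\sum_{A2^l\le k\le3A2^l}c_{l,k}\Delta_{k,2^l},\qquad\sum_k|c_{l,k}|\le C(K/2^l)^{n-1}.\tag{9}$$

*Step 2: adding the relations.* Put
$$g_\pm=\sum_{l=m}^{l_*}\sum_k(c_{l,k}\Delta_{k,2^l})^\pm.$$
Summing (9) over $l$ gives
$$z^K+f_m^-+g_-=f_m^++g_+.\tag{10}$$
The essential estimate is the geometric sum
$$\sum_{l=m}^{l_*}\sum_k|c_{l,k}|k^n\le C\sum_{l\le l_*}K^{n-1}2^l\le CK^n.\tag{11}$$
In particular, $w(g_\pm)\le CK^n$. In the rest of this proof, an $I$ without subscript denotes an identity matrix of size $O(K^n)$, whose size may change between occurrences.

Take $|c_{l,k}|$ copies of the equivalence in Proposition 4 with $j=2^l$, reversed when $c_{l,k}<0$. Form the direct sum over $k$ and $l\ge m$. Direct sums preserve sparseness, so (11) gives
$$P[g_+]\oplus I\simeq P[g_-]\oplus I.$$
Together with (10), this yields
$$P_K\oplus P[f_m^-]\oplus P[g_-]\oplus I\simeq P[f_m^+]\oplus P[g_-]\oplus I.$$
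Add $P^\perp[f_m^-]\oplus P^\perp[g_-]$ to both sides and use (7). We obtain
$$P_K\oplus I\simeq Q_{K,m}\oplus I,\qquad Q_{K,m}:=P[f_m^+]\oplus P^\perp[f_m^-].\tag{12}$$
Only a fixed number of equivalences have been composed, so the constants are independent of $K$ and $m$.

*Step 3: proof of (b).* If $2^m\ge\theta K$, the construction involves a number of summands bounded in terms of $\theta$. All of them are at scales comparable to $K$. Each equivalence used is then local at scale $K$. This includes the reorderings of summands, which do not move points in $M$. So (12) gives (b).

*Step 4: proof of (a).* First take $m=0$. The exponents in $f_0$ are at most $3A$, so $Q_{K,0}$ is a direct sum of matrices of bounded size. Diagonalizing each of them, we get from (12)
$$P_K\oplus I\simeq I.$$
Adding $1_{X_K}-P_K$ to both sides shows that also $(1_{X_K}-P_K)\oplus I\simeq I$. Both statements hold trivially for the finitely many $K<A$.

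Now let $m$ be arbitrary. Apply these two statements, with $k$ in place of $K$, to each summand $P_k$ or $1_{X_k}-P_k$ of $Q_{K,m}$, and take the direct sum. This gives $Q_{K,m}\oplus I_{N'}\simeq I_{N''}$ with $N''\le Cw(f_m)$. By (8), and by adding a further identity matrix, (a) follows. ∎

## 5. Cancellation

The identity summands in Proposition 5(b) may be much larger than $d_K$. We now show that a local equivalence can be carried out one thin shell at a time, so that few extra coordinates are in use at any moment.

**Lemma 6.** Let $P,Q$ be projections on configurations at scale $k$, and suppose that $P\oplus1_X\sim Q\oplus1_Y$ for configurations $X,Y$. Fix $\varepsilon>0$. For all large $k$ and every integer
$$N\ge\operatorname{rk}P+\operatorname{rk}Q+\varepsilon k^n,$$
we have $P\oplus I_{N-\operatorname{rk}P}\simeq Q\oplus I_{N-\operatorname{rk}Q}$. The constants depend on $\varepsilon$ and on those in the hypothesis, but not on $k$ or $N$.

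*Proof.* Let $W$ be local, with $W^*W=E:=P\oplus1_X$ and $WW^*=Q\oplus1_Y$. Choose $t>0$ such that $\|W\|_{(2t)}$ is bounded. In this proof, $\approx$ refers to the norm $\|\cdot\|_{(t)}$ and to $k\to\infty$.

Fix $x_0\in M$ and a small $\eta>0$. Partition $M$ into the shells
$$M_i=\{x:(i-1)\eta\le\operatorname{dist}(x,x_0)<i\eta\},\qquad1\le i\le m.$$
Let $X_{(i)}$ and $Y_{(i)}$ be the parts of $X$ and $Y$ over $M_i$; for other values of $i$ they are empty. We write $X_{>i}$, $Y_{<i}$ and so on for the corresponding unions.

The $\eta$-neighbourhood of $M_i$ has volume at most $C\eta$. Indeed, it lies in the image under $\exp_{x_0}$ of a Euclidean shell of width at most $3\eta$ and bounded radius. Hence $|Y_{(i)}|\le C\eta k^n$ once $k^{-1/2}\le\eta$. Fix $\eta$ so small that
$$|Y_{(i)}|\le\varepsilon k^n/3$$
for large $k$. The number $m$ of shells is now fixed.

Shells whose indices differ by at least $2$ are at $\delta_k$-distance at least $\eta\sqrt k$. So the part of $W$ joining such shells has norm $O(e^{-t\eta\sqrt k})$. For $0\le l\le i\le m+1$, the projections
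$$a_i=1_{X_{>i}},\qquad b_l=W^*1_{Y_{<l}}W$$
are therefore subprojections of $E$ with $a_ib_l\approx0$. By Lemma 1(a), there are projections
$$G_{i,l}\approx E-a_i-b_l.$$
At the two ends we may take $G_{0,0}=P\oplus0\sim P$ and $G_{m+1,m+1}=W^*(Q\oplus0)W\sim Q$.

We have $a_i-a_{i+1}=1_{X_{(i+1)}}$ and $b_{i+1}-b_i\sim1_{Y_{(i)}}$. For $0\le i\le m$, Lemma 1(c) gives
$$G_{i,i}\oplus1_{X_{(i+1)}}\ \sim\ G_{i+1,i}\ \sim\ G_{i+1,i+1}\oplus1_{Y_{(i)}}.\tag{13}$$
It also gives $E\sim G_{i+1,i}\oplus a_{i+1}\oplus b_i$, so that
$$\operatorname{rk}G_{i+1,i}=\operatorname{rk}P+|X_{\le i+1}|-|Y_{<i}|.$$

The operator $W$ is isometric on $\ell^2(X_{\le i+1})$, and $1_{Y_{>i+2}}W1_{X_{\le i+1}}$ has norm less than $1$ for large $k$. Hence $(Q\oplus1_{Y_{\le i+2}})W$ is injective on $\ell^2(X_{\le i+1})$. This gives $|X_{\le i+1}|\le\operatorname{rk}Q+|Y_{\le i+2}|$, and therefore
$$\operatorname{rk}G_{i+1,i}\le\operatorname{rk}P+\operatorname{rk}Q+|Y_{(i)}|+|Y_{(i+1)}|+|Y_{(i+2)}|\le N.$$

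We can thus add an identity matrix to (13) to bring the rank to exactly $N$. After relabelling coordinates,
$$G_{i,i}\oplus I_{N-\operatorname{rk}G_{i,i}}\simeq G_{i+1,i+1}\oplus I_{N-\operatorname{rk}G_{i+1,i+1}}.$$
Composing these $m+1$ equivalences proves the lemma. ∎

## 6. Proofs of the main results

**Proposition 7.** We have $P_K\simeq I_{d_K}$, uniformly for $K\ge1$.

*Proof.* Finitely many $K$ can be handled by enlarging the constants, so let $K$ be large. Take $\beta$ from Lemma 2 and $C_0$ from Proposition 5. Fix $\theta>0$ with $2A\theta\le1$ and $2C_0\theta\le\beta/2$.

Choose $m\ge0$ with $\theta K\le2^m<2\theta K$, and let $Q=Q_{K,m}$. Then
$$\operatorname{rk}Q\le C_0K^{n-1}2^m\le\tfrac12\beta K^n\le d_K.\tag{14}$$
Lemma 2(b) and Proposition 5(b) give
$$R_K\oplus1_{Y_K\sqcup X}\sim Q\oplus1_Y.$$
Moreover,
$$d_K=\operatorname{rk}R_K+|Y_K|\ge\operatorname{rk}R_K+\operatorname{rk}Q+\tfrac12\beta K^n.$$
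So Lemma 6 applies to $R_K$ and $Q$, with $N=d_K$ and $\varepsilon=\beta/2$. We obtain
$$P_K\simeq R_K\oplus I_{|Y_K|}\simeq Q\oplus I_{d_K-\operatorname{rk}Q}\simeq I_{d_K},$$
where the last step uses Proposition 5(a) and (14). ∎

**Proof of Theorem A.** By Lemma 2(a), there is a local operator $U$ with $U^*U=P_k$ and $UU^*=\Pi_k$. Its columns $\varphi_\lambda$, $\lambda\in X_k$, form a Parseval frame of $H_k$ with respect to $\mu_k$. Locality gives
$$|\varphi_\lambda(x)|\le Ce^{-t\delta_k(x,\lambda)}$$
for a fixed $t>0$.

By Proposition 7, there is a sparse matrix $v:\ell^2(X_k)\to\mathbb C^{d_k}$ with $v^*v=P_k$ and $vv^*=I_{d_k}$. Then $v\circ U^*:H_k\to\mathbb C^{d_k}$ is unitary. This is the Wilson-type factorization described in the introduction. It is the coefficient map of the $\mu_k$-orthonormal basis
$$\tilde e_i=\sum_\lambda\overline{v(i,\lambda)}\,\varphi_\lambda.$$
The sections $e_{k,i}=k^{n/2}\tilde e_i$ are orthonormal with respect to $dV$.

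For $0<q\le1$, we have
$$|\tilde e_i(x)|^q\le C\sum_\lambda|v(i,\lambda)|^qe^{-qt\delta_k(x,\lambda)}.$$
Sum over $i$, or integrate over $x$. Sparseness, (3) and the volume bounds give
$$\sup_x\sum_i|\tilde e_i(x)|^q\le C_q,\qquad\max_i\int|\tilde e_i|^q\,d\mu_k\le C_q.\tag{15}$$
This is (1).

Estimate (2) says that $\|f\|_{L^p(\mu_k)}$ is comparable to $\|a\|_{\ell^p}$ for $f=\sum a_i\tilde e_i$. For $1\le p\le\infty$, apply Schur's test using (15) with $q=1$. It bounds both the synthesis map $\ell^p\to L^p(\mu_k)$ and the coefficient map $L^p(\mu_k)\to\ell^p$, independently of $p$ and $k$.

Let $0<p<1$. The upper bound follows from $|f|^p\le\sum|a_i|^p|\tilde e_i|^p$ and (15). For the lower bound we use the sub-mean value inequality
$$|f(x)|^p\le C_p\int_{\delta_k(x,y)<1}|f(y)|^p\,d\mu_k(y),\qquad f\in H_k.$$
It holds because $L$ has a holomorphic frame $u$ near $x$ with $\log|u|^2=O(\operatorname{dist}(x,\cdot)^2)$, uniformly in $x$, and because $|g|^p$ is plurisubharmonic for holomorphic vector-valued $g$.

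Partition $M$ into cells $B$ of a fixed size, as in §2.4. Since $a=vU^*f$,
$$\|a\|_{\ell^p}^p\le C_p\sum_\lambda|\langle f,\varphi_\lambda\rangle|^p\le C_p\sum_\lambda\sum_Be^{-pt\delta_k(x_B,\lambda)}\sup_B|f|^p\le C_p\sum_B\sup_B|f|^p.$$
By the sub-mean value inequality and bounded overlap, the last sum is at most $C_p\int|f|^p\,d\mu_k$. This proves (2). ∎

**Proof of Corollary B.** As in [19], apply the discrete Fourier transform:
$$s_{k,l}=d_k^{-1/2}\sum_{r=1}^{d_k}\exp(2\pi i\,lr/d_k)\,e_{k,r},\qquad1\le l\le d_k.$$
These sections form an orthonormal basis of $H_k$. By (1) with $q=1$, we have $\|s_{k,l}\|_{L^\infty}\le C(k^n/d_k)^{1/2}$. This is bounded, since $d_k\ge\beta k^n$ for all large $k$. ∎

**Proof of Corollary C.** The case $k=0$ is trivial. For $k\ge1$, apply (2) to $\mathcal O(1)\to\mathbb{CP}^n$ with the Fubini–Study metric. ∎

## References

1. M. F. Atiyah, R. Bott, A. Shapiro, *Clifford modules*, Topology 3 (1964), suppl. 1, 3–38.
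2. C. Bargetz, A. Debrouwere, E. A. Nigsch, *Sequence space representations for spaces of smooth functions and distributions via Wilson bases*, arXiv preprint, July 2021.
3. J. Bourgain, *Applications of the spaces of homogeneous polynomials to some problems on the ball algebra*, Proc. Amer. Math. Soc. 93 (1985), 277–283.
4. J. Bourgain, *Homogeneous polynomials on the ball and polynomial bases*, Israel J. Math. 68 (1989), 327–347.
5. J. Bourgain, *On uniformly bounded bases in spaces of holomorphic functions*, Amer. J. Math. 138 (2016), 571–584.
6. F. Dai, J. Ran, *Uniformly bounded real orthonormal bases of spherical harmonics and spherical polynomials*, arXiv:2612.12442.
7. X. Dai, K. Liu, X. Ma, *On the asymptotic expansion of Bergman kernel*, J. Differential Geom. 72 (2006), 1–41.
8. I. Daubechies, S. Jaffard, J.-L. Journé, *A simple Wilson orthonormal basis with exponential decay*, SIAM J. Math. Anal. 22 (1991).
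9. S. K. Donaldson, *Symplectic submanifolds and almost-complex geometry*, J. Differential Geom. 44 (1996), 666–705.
10. F. Gonçalves, J. P. Ferreira, M. Radziwiłł, *Uniformly bounded orthonormal bases of homogeneous polynomials on the complex sphere*, arXiv:2610.14160.
11. M. He, P. Wang, F. Zhang, Z. Zhu, *Uniformly bounded real spherical harmonic bases in dimensions three and higher*, arXiv:2611.41316.
12. M. Lassak, S. J. Szarek, *Banach–Mazur distance and related methods of comparing convex bodies*, arXiv:2611.21947.
13. N. Lev, J. Ortega-Cerdà, *Equidistribution estimates for Fekete points on complex manifolds*, J. Eur. Math. Soc. 18 (2016), 425–464.
14. M. Ludewig, G. C. Thiang, *Large-scale geometry obstructs localization*, arXiv:2204.12895.
15. X. Ma, G. Marinescu, *Holomorphic Morse Inequalities and Bergman Kernels*, Progr. Math. 254, Birkhäuser, 2007.
16. X. Ma, G. Marinescu, *Exponential estimate for the asymptotics of Bergman kernels*, Math. Ann. 362 (2015), 1327–1347.
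17. J. Marzo, J. Ortega-Cerdà, *Uniformly bounded orthonormal polynomials on the sphere*, arXiv:1405.5417.
18. J. Ryll, P. Wojtaszczyk, *On homogeneous polynomials on a complex ball*, Trans. Amer. Math. Soc. 276 (1983), 107–116.
19. B. Shiffman, *Uniformly bounded orthonormal sections of positive line bundles on complex manifolds*, arXiv:1404.1508.
20. P. Wang, F. Zhang, Z. Zhu, *Rudin's problem on uniformly bounded homogeneous orthonormal bases*, arXiv:2610.29946.
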